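# Murphy's law fails for moduli of Fano varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Petracci raised the question whether K-moduli of Fano varieties satisfy Murphy's law, either in Vakil's sense or up to retraction. We show that both forms fail, for the moduli stack and for its good moduli space. The reason is that every affine chart of the stack of klt Fano varieties admits a lifting of Frobenius modulo $p^2$ for almost all $p$, even if it is non-reduced or reducible. In particular, the stack is Du Bois wherever it is normal. In contrast, we show that every singularity type occurs arbitrarily close to the origin in the Kuranishi space of some smooth projective toric variety.

## 1. Introduction

A *Fano variety* is a complex projective klt variety $X$ of positive dimension with $-K_X$ ample. A *family* of Fano varieties is a flat projective morphism $\mathcal X\to U$ with Fano fibres that satisfies Kollár's condition: every $\omega^{[m]}_{\mathcal X/U}$ is flat over $U$ and commutes with base change.

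Families form an algebraic stack $\mathcal F$, locally of finite type over $\mathbb C$, with affine diagonal [BHLLX]. The *K-moduli stack* $\mathcal M\subset\mathcal F$ is the open substack of K-semistable varieties. Its good moduli space $M$ is the *K-moduli space* [Xu]. Let $M^s\subset M$ be the K-stable locus. We allow all dimensions and volumes.

A moduli space satisfies *Murphy's law* if every singularity of finite type over $\mathbb Z$ appears on it, up to smooth factors [Va]. Jelisiejew [Je] introduced the weaker *Murphy's law up to retraction*. A singularity that appears in either sense also occurs in the following sense.

**Definition.** Let $T$ be a $\mathbb C$-scheme of finite type and let $t\in T(\mathbb C)$. We say that $(T,t)$ *occurs up to retraction* on a stack $\mathcal N$ if there are an affine scheme $V$ of finite type, smooth over $\mathcal N$, a point $v\in V(\mathbb C)$, and local $\mathbb C$-algebra maps
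$$\widehat{\mathcal O}_{T,t}\to\widehat{\mathcal O}_{V,v}\to\widehat{\mathcal O}_{T,t}$$
whose composite is the identity.

### Previous results

Kaloghiros and Petracci [KP] showed that $\mathcal M$ and $M$ can be non-reduced and locally reducible. Petracci [Pe] showed that they can have arbitrarily many local branches. He also showed that the deformation space of every isolated Gorenstein toric threefold singularity occurs on $\mathcal M$ up to retraction. In November 2026, Petracci and Villa [PV] found non-reduced points in the K-stable locus.

In the other direction, $\mathcal F$ is known to be smooth at Fano manifolds, at del Pezzo surfaces, at terminal threefolds, and at local complete intersections with isolated or 1-Du Bois singularities. The last four results are due to Hacking–Prokhorov, Sano, Tenie and Friedman–Laza; see [PV, §1] for references. I know of no earlier result that excludes a singularity type from all of $\mathcal M$ or $M$.

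Discussing both forms of the law, Petracci writes that "it is not clear to us whether Murphy's law should hold for K-moduli of Fano varieties at all" [Pe, §1.2]. We settle this question.

### New results

An affine scheme is *of F-liftable type* if, roughly, its reductions modulo all large primes $p$ lift modulo $p^2$ together with their Frobenius morphisms. The precise definition is in §2.

**Theorem A.** *Every affine scheme of finite type that is smooth over $\mathcal F$ is of F-liftable type.*

**Theorem B.** *Suppose that $(T,t)$ occurs up to retraction on $\mathcal F$ (for instance on $\mathcal M$) or on $M^s$.*

1. *If $T$ is normal at $t$, then it is Du Bois at $t$. If it is also $\mathbb Q$-Gorenstein at $t$, then it is log canonical there.*
2. *If $t$ is an isolated complete intersection singular point of dimension at least three, then it is a three-dimensional ordinary double point.*

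So even $x_1^2+\dots+x_5^2=0$ does not occur on the K-moduli stack. The full moduli space needs a separate argument, because its stabilizers need not be linearly reductive modulo $p$.

**Theorem C.** *Let $\Gamma$ be a smooth projective curve of genus at least two, and let $L$ be an ample line bundle on $\Gamma$. The vertex of the cone $\operatorname{Spec}\bigoplus_{m\ge0}H^0(\Gamma,L^m)$ does not occur up to retraction on $M$.*

The singularity $x^4+y^4+z^4=0$ is such a cone, and it is Gorenstein but not log canonical. Theorems B and C therefore give the following.

**Corollary.** *Neither the K-moduli stack nor the K-moduli space satisfies Murphy's law, even up to retraction and even if all dimensions are allowed.*

The last theorem shows that varieties of Fano type behave quite differently.

**Theorem D.** *Let $S$ be a scheme of finite type over $\mathbb Z$ and let $s\in S(\mathbb C)$. There is a smooth projective toric variety whose Kuranishi space has, in every neighbourhood of the origin, a point with the singularity type of $(S_{\mathbb C},s)$.*

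Ilten and Turo [IT] showed that toric manifolds can be obstructed, and observed that Murphy's law fails at the origin itself. Ilten and Robins [IR] found generically non-reduced components and cubic obstructions, and posed the problem of determining which deformation spaces occur. Theorem D shows that any answer must accommodate all singularities. Murphy's law was previously known for moduli of toric vector bundles [Pa, No].

### Method and credit

In §6 we use an idea from Wang's work on Stanley–Reisner rings of matroids [Wa, §8]. If tangent classes lie in independent fine degrees and obstructions lie only in squarefree degrees, then the grading dictates the obstruction equations. For a pair of classes, the cup product is the whole obstruction. We apply this idea directly to prove Theorem D.

Theorem A explains why no such construction can work with Fano varieties. A Fano variety need not have a fine grading, but two features of the fine-graded setting have analogues modulo $p$. Multiplication of all degrees by $p$ resembles Frobenius. Projection onto the degrees divisible by $p$ resembles a Frobenius splitting. The conclusion of Theorem A generalizes the fact that $t_i\mapsto t_i^p$ preserves monomial base rings such as Wang's $\mathbb Z[t]/(t_0\cdots t_{m-1})$.

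The tool that exploits the splitting is the canonical lifting over Witt vectors of Zdanowicz [Zd] and Achinger–Zdanowicz [AZ]. The latter used it to lift Frobenius on the deformation spaces of unobstructed smooth ordinary Calabi–Yau varieties. We carry it out over an arbitrary Hilbert scheme of Gorenstein graded rings and apply it to anticanonical rings. No theorem of [Wa] is assumed.

## 2. Frobenius structures

Throughout, $k=\overline{\mathbb F}_p$ and $W=W(k)$. For an $\mathbb F_p$-algebra $D$, the ring $W_2(D)$ is the set $D\times D$ with
$$(a,b)+(a',b')=(a+a',\,b+b'+\gamma(a,a')),\qquad (a,b)(a',b')=(aa',\,a^pb'+a'^pb),$$
where $\gamma(x,y)=(x^p+y^p-(x+y)^p)/p\in\mathbb Z[x,y]$.

Put $\iota(b)=(0,b)$. The first projection $W_2(D)\to D$ has square-zero kernel $\iota(D)$, and
$$(a,b)\cdot\iota(b')=\iota(a^pb').\tag{1}$$
If $D$ is a $k$-algebra, then $W_2(D)$ is a $W$-algebra.

A *Frobenius structure* on a $W$-algebra $C$ is a $W$-algebra map
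$$C\to W_2(C/p),\qquad c\mapsto(c\bmod p,\ \delta c).$$
Given one, $c\mapsto c^p+p\,\delta c$ is an endomorphism of $C/p^2$ that lifts Frobenius and is compatible with the Frobenius of $W$. So if $C$ is flat over $W$, then $C/p$ is F-liftable in the usual sense.

Let $V$ be an affine $\mathbb C$-scheme of finite type. A *model* of $V$ is an affine scheme $V_\Lambda$ of finite type over a finitely generated subring $\Lambda\subset\mathbb C$, with $V_\Lambda\otimes_\Lambda\mathbb C=V$. A *specialization* is a ring map $\Lambda\to W$, for any prime $p$. It gives schemes $V_W$ and $V_k$.

After inverting one element, $\Lambda$ is smooth over $\mathbb Z$, and then every map $\Lambda\to k$ lifts to $W$. So specializations exist for almost all $p$.

**Definition 2.1.** The scheme $V$ is *of F-liftable type* if it has a model such that $\mathcal O(V_W)$ has a Frobenius structure for every specialization.

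The condition persists when $\Lambda$ is enlarged, and any two models become isomorphic after enlargement. We enlarge $\Lambda$ without comment to spread out finitely many morphisms and their properties.

**Lemma 2.2.** *All schemes in this lemma are affine and of finite type over $\mathbb C$.*

1. *Let $T'\xrightarrow{g}V\xrightarrow{f}T$ be morphisms with $fg$ smooth. If $V$ is of F-liftable type, so is $T'$. In particular, the property passes to retracts of $V$ and to schemes smooth over $V$.*
2. *If $V$ is covered by affine open subschemes of F-liftable type, then $V$ is of F-liftable type.*
3. *If $V$ is of F-liftable type and a finite group $G$ acts on $V$, then $V/G$ is of F-liftable type.*

*Proof.* Choose common models and fix a specialization.

(1) The composite
$$\mathcal O(T_W)\to\mathcal O(V_W)\to W_2(\mathcal O(V_k))\to W_2(\mathcal O(T'_k))$$
lifts the map $\mathcal O(T_W)\to\mathcal O(T'_k)$. The morphism $T'_W\to T_W$ is smooth, and $W_2(\mathcal O(T'_k))\to\mathcal O(T'_k)$ is a square-zero extension. By the infinitesimal lifting property, the composite extends to a Frobenius structure on $\mathcal O(T'_W)$.

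(2) A Frobenius structure is an extension of the inclusion $V_k\to V_W$ to a $W$-morphism on the square-zero thickening $\operatorname{Spec}W_2(\mathcal O(V_k))$. Extensions exist locally. They therefore form a torsor under the quasi-coherent sheaf $\mathcal Hom(\Omega_{V_k/k},F_*\mathcal O_{V_k})$. This torsor is trivial because $V_k$ is affine.

(3) We may assume that $|G|$ is invertible in $\Lambda$, so that taking invariants commutes with base change. Let $\rho$ be the averaging operator on $\mathcal O(V_k)$. It fixes the invariants and is linear over them. By the formulas for $W_2$, the map $c\mapsto(c\bmod p,\ \rho(\delta c))$ is a Frobenius structure on $\mathcal O(V_W)^G$. ∎

**Lemma 2.3.** *Let $T$ and $V$ be affine of finite type over $\mathbb C$, and suppose that $\widehat{\mathcal O}_{T,t}$ is a retract of $\widehat{\mathcal O}_{V,v}$. Then there are affine étale neighbourhoods $(T',t')$ of $t$ and $(V',v')$ of $v$, and pointed morphisms $T'\xrightarrow{g}V'\xrightarrow{f}T$, with $fg$ étale.*

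*Proof.* Apply Artin approximation [Ar] twice. This gives first $f$ and then $g$, agreeing with the two formal maps modulo the squares of the maximal ideals. The endomorphism of $\widehat{\mathcal O}_{T,t}=\widehat{\mathcal O}_{T',t'}$ induced by $fg$ is the identity on $\mathfrak m/\mathfrak m^2$. Hence it is surjective, and so bijective because the ring is noetherian. Thus $fg$ is étale at $t'$. Shrink $T'$. ∎

## 3. Hilbert schemes of split Gorenstein rings

Fix positive degrees for variables $x_1,\dots,x_r$ and a function $h:\mathbb N\to\mathbb N$ with $h(0)=1$. Consider the functor that sends a ring $A$ to the set of graded quotients $B$ of $A[x_1,\dots,x_r]$ with each $B_d$ locally free of rank $h(d)$. By Haiman and Sturmfels [HS, Theorem 1.1 and Corollary 1.2], it is represented by a projective $\mathbb Z$-scheme $H$.

A ring $R$ of characteristic $p$ is *F-split* if $R\to F_*R$ has an $R$-linear left inverse.

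**Proposition 3.1.** *Let $\operatorname{Spec}C\subset H_W$ be an affine open subscheme. Put $A=C/p$, and let $B$ be the universal graded $A$-algebra. Suppose that $B/\mathfrak mB$ is Gorenstein and F-split for every maximal ideal $\mathfrak m$ of $A$. Then $C$ has a Frobenius structure.*

Nothing is assumed about the singularities of $C$.

*Proof.* Let $B'=B\otimes_{A,F}A$, and consider the relative Frobenius
$$\Phi:B'\to B,\qquad b\otimes a\mapsto b^pa.$$
It is finite and maps $B'_d$ into $B_{pd}$. Put $N_d=B_{pd}$ and $N=\bigoplus_dN_d$. Then $N$ is a direct summand of the $B'$-module $B$. It is a finitely generated graded $B'$-module and is flat over $A$.

**Step 1. There is a degree-preserving $B'$-linear map $\sigma:N\to B'$ with $\sigma(1)=1$.**

Choose a resolution $P_\bullet\to N$ by finitely generated graded free $B'$-modules. Let $K^\bullet$ be the degree-zero part of $\operatorname{Hom}_{B'}(P_\bullet,B')$. It is a complex of finite projective $A$-modules, and $H^0(K^\bullet)=\operatorname{Hom}_{B'}(N,B')_0$.

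Fix a maximal ideal $\mathfrak m$, and put $R=B/\mathfrak mB$ and $\overline N=N/\mathfrak mN$. Since $A/\mathfrak m=k$ is perfect, the ring $B'/\mathfrak mB'=R\otimes_{k,F}k$ is identified with $R$. Under this identification $\Phi$ becomes the Frobenius of $R$. So $\overline N$ is a direct summand of $F_*R$, and is therefore a maximal Cohen–Macaulay $R$-module.

Since $R$ is Gorenstein, $\operatorname{Ext}^1_R(\overline N,R)=0$. By flatness, $P_\bullet\otimes_Ak$ resolves $\overline N$. Hence $H^1(K^\bullet\otimes_Ak)=0$. By cohomology and base change, the map
$$\operatorname{Hom}_{B'}(N,B')_0\to\operatorname{Hom}_R(\overline N,R)_0$$
is surjective.

Restrict a splitting $F_*R\to R$ to $\overline N$ and take its degree-zero component. This map sends $1$ to $1$, so any lift $\sigma$ of it has $\sigma(1)\notin\mathfrak m$. The values $\sigma(1)\in B'_0=A$ therefore form an ideal contained in no maximal ideal. This proves Step 1.

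Fix such a $\sigma$. By linearity, $\sigma\Phi=\mathrm{id}_{B'}$.

**Step 2. The algebra $B$ lifts to a flat graded $W_2(A)$-algebra.**

Put $E_d=B_d\times B_{pd}\subset W_2(B)$. Since $\gamma$ is homogeneous of degree $p$, each $E_d$ is an additive subgroup. Moreover $E_dE_e\subset E_{d+e}$ and $E_0=W_2(A)$. So $E=\bigoplus_dE_d$ is a graded $W_2(A)$-algebra, with an exact sequence
$$0\to N\xrightarrow{\iota}E\to B\to0.$$

By (1) and the $B'$-linearity of $\sigma$, the subgroup $\iota(\ker\sigma)$ is a homogeneous ideal. Define
$$\widetilde B=E/\iota(\ker\sigma).$$
Identifying $N/\ker\sigma$ with $B'$ by $\sigma$ gives an exact sequence
$$0\to B'\to\widetilde B\to B\to0.$$

Let $J=\iota(A)\subset W_2(A)$. By (1), $J\cong F_*A$ as an $A$-module, and $J$ annihilates the ideal $B'\subset\widetilde B$. Multiplication therefore induces a map $B\otimes_AJ\to B'$, given by
$$b\otimes\iota(a)\longmapsto\sigma(b^pa)=b\otimes a.$$
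This map is bijective. Hence $J\widetilde B=B'$, the quotient $\widetilde B/J\widetilde B=B$ is flat over $A$, and $\widetilde B\otimes_{W_2(A)}J\to\widetilde B$ is injective. By the flatness criterion for the nilpotent ideal $J$, the algebra $\widetilde B$ is flat over $W_2(A)$.

**Step 3. The classifying map.**

Since $J$ is nilpotent, the classes of the elements $(x_i,0)$ generate $\widetilde B$ as a $W_2(A)$-algebra. The ring $W_2(A)$ is noetherian, because $A$ is of finite type over $k$. So each $\widetilde B_d$ is locally free, necessarily of rank $h(d)$.

Thus $\widetilde B$ defines a $W$-morphism $\operatorname{Spec}W_2(A)\to H_W$ extending the inclusion of $\operatorname{Spec}A$. It factors through the open subscheme $\operatorname{Spec}C$, since $\operatorname{Spec}W_2(A)$ and $\operatorname{Spec}A$ have the same points. The resulting map $C\to W_2(A)$ is a Frobenius structure. ∎

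To pass to characteristic zero we use the theorem of Hara [Ha] and Mehta–Srinivas [MS]. Let $D$ be a finitely generated domain of characteristic zero, and consider a finitely generated $D$-algebra whose geometric generic fibre has rational singularities. The theorem says that the closed fibres over a dense open subset of $\operatorname{Spec}D$ are F-rational.

If the generic fibre is also Gorenstein, we can shrink the open subset so that these fibres are Gorenstein. They are then F-split, because Gorenstein F-rational rings are F-regular.

**Corollary 3.2.** *Let $H^\circ\subset H_{\mathbb C}$ be an affine open subscheme whose $\mathbb C$-points all parametrize Gorenstein rings with rational singularities. Then $H^\circ$ is of F-liftable type.*

*Proof.* Choose a model $H^\circ_\Lambda$ that is an affine open subscheme of $H_\Lambda$. Call a closed point of it *bad* if the corresponding ring is not both Gorenstein and F-split. Let $Z$ be an irreducible component of the closure of the set of bad points. Bad points are dense in $Z$.

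Suppose that $Z$ dominates $\operatorname{Spec}\Lambda$. Then its function field embeds in $\mathbb C$ over $\Lambda$. So the geometric generic fibre over $Z$ is Gorenstein with rational singularities. By the theorem just recalled, a dense open subset of $Z$ contains no bad point. This is a contradiction.

Hence, after inverting one element of $\Lambda$, there are no bad points. Both properties are preserved by extension from a finite field to $k$. So Proposition 3.1 applies to $H^\circ_W$ for every specialization. ∎

## 4. Proof of Theorem A

For a Fano variety $X$, consider the full anticanonical ring
$$R(X)=\bigoplus_{m\ge0}H^0(X,\mathcal O_X(-mK_X)).$$
It is a finitely generated normal domain. Its Proj is $X$, and $\mathcal O(m)=\mathcal O_X(-mK_X)$ for all $m$.

If $eK_X$ is Cartier, the spectrum of the $e$-th Veronese subring is klt [Ko, Lemma 3.1]. The map to it from $\operatorname{Spec}R(X)$ is finite and étale in codimension one. So $R(X)$ is klt, and in particular it has rational singularities. By [Wat, Theorem 2.8], its canonical module is
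$$\bigoplus_mH^0(X,\mathcal O_X(K_X-mK_X))=R(X)(-1).$$
Thus $R(X)$ is Gorenstein, even when $X$ is not.

**Lemma 4.1.** *Choose homogeneous generators of $R(X)$ of positive degree, giving a point $[R(X)]\in H(\mathbb C)$. This point has an affine open neighbourhood $H^\circ=\operatorname{Spec}A$ in $H_{\mathbb C}$, with universal algebra $B$, such that:*

1. *all fibres of $B$ are Gorenstein with rational singularities;*
2. *$\mathcal Y=\operatorname{Proj}B\to H^\circ$ is a family of Fano varieties.*

*Proof.* Start with any affine neighbourhood and shrink it as needed.

(1) Consider the points of $\operatorname{Spec}B$ at which the fibre is Gorenstein with rational singularities. They form an open set; for rationality this is Elkik's theorem [El, Théorème 4]. The set is $\mathbb G_m$-invariant and contains the vertex over $[R(X)]$. So it contains all nearby vertices, and hence all nearby fibres.

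(2) By (1), $\omega_{B/A}$ is a graded invertible $B$-module whose formation commutes with base change. Lift the degree-one generator of $\omega_{R(X)}$ to a homogeneous element of $\omega_{B/A}$. The lift generates on an invariant open set containing the vertex over $[R(X)]$. After shrinking we obtain
$$\omega_{B/A}\cong B(-1).\tag{2}$$

The sheaves $\mathcal O_{\mathcal Y}(m)$ are given by graded pieces of homogeneous localizations of $B$. So they are flat over $A$ and commute with base change. The fibres of $B$ are normal and Cohen–Macaulay. Hence the fibres of $\mathcal Y$ are normal, and the restrictions of $\mathcal O_{\mathcal Y}(m)$ to them are maximal Cohen–Macaulay.

Let $j:\mathcal Y^\circ\hookrightarrow\mathcal Y$ be the open set on which $\mathcal Y$ is smooth over $A$ and $\mathcal O(1)\otimes\mathcal O(-1)\to\mathcal O$ is surjective. It contains the smooth locus of $X$. Its complement is proper over $A$. After shrinking, the complement has codimension at least two in every fibre.

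Over $\mathcal Y^\circ$, the punctured cone is a $\mathbb G_m$-torsor. There we have $\mathcal O(m)=\mathcal O(1)^{\otimes m}$, and (2) gives $\omega_{\mathcal Y^\circ/A}\cong\mathcal O(-1)$.

A flat coherent sheaf with maximal Cohen–Macaulay fibres equals $j_*$ of its restriction to $\mathcal Y^\circ$ [HK, Proposition 3.5]. Therefore
$$\omega^{[m]}_{\mathcal Y/A}\cong\mathcal O_{\mathcal Y}(-m)\qquad\text{for all }m\in\mathbb Z.$$
This proves Kollár's condition and shows that $-K$ is ample on every fibre. Being klt is open in such a family, so a last shrinking proves (2). ∎

*Proof of Theorem A.* Let $U$ be affine of finite type, and let $U\to\mathcal F$ be smooth, with family $\mathcal X\to U$. By Lemma 2.2(2), it suffices to treat a neighbourhood of a closed point $u$. We may assume that $U$ is connected.

For every fibre $X$, Kawamata–Viehweg vanishing gives $H^i(X,\mathcal O_X(-mK_X))=0$ for $i>0$ and $m\ge0$. By Kollár's condition, the finitely generated $\mathcal O(U)$-algebra
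$$\mathcal R=\bigoplus_{m\ge0}H^0\bigl(\mathcal X,\omega^{[-m]}_{\mathcal X/U}\bigr)$$
therefore has locally free graded pieces and commutes with base change. Also $\mathcal X=\operatorname{Proj}\mathcal R$.

A choice of homogeneous generators of $\mathcal R$ gives a morphism $g:U\to H_{\mathbb C}$ with $g(u)=[R(\mathcal X_u)]$. Take $H^\circ$ and $\mathcal Y$ as in Lemma 4.1, and shrink $U$ so that $g(U)\subset H^\circ$. By Corollary 3.2, $H^\circ$ is of F-liftable type.

The family $\mathcal Y$ defines a morphism $H^\circ\to\mathcal F$. Put
$$U'=U\times_{\mathcal F}H^\circ.$$
This is an affine scheme of finite type, because $\mathcal F$ has affine diagonal. It is smooth over $H^\circ$, because $U$ is smooth over $\mathcal F$. By Lemma 2.2(1), $U'$ is of F-liftable type.

The isomorphism $\mathcal X\cong g^*\mathcal Y$ gives a section of $U'\to U$. So $U$ is a retract of $U'$, and Lemma 2.2(1) applies again. ∎

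## 5. Proofs of Theorems B and C

### Proof of Theorem B

We may assume that $T$ is affine. Let $(V,v)$ be as in the definition of occurrence up to retraction.

If $V$ is smooth over $\mathcal F$, it is of F-liftable type by Theorem A.

Suppose instead that $V$ is smooth over $M^s$. The scheme $M^s$ is the coarse space of a separated Deligne–Mumford open substack of $\mathcal M$. So it is étale locally of the form $U/G$, with $G$ finite and $U$ affine and étale over $\mathcal M$. By Theorem A and Lemma 2.2(3) and (1), an affine étale neighbourhood of $v$ is of F-liftable type. Replace $V$ by it.

In both cases, Lemmas 2.3 and 2.2(1) give an affine étale neighbourhood $(T',t')$ of $t$ of F-liftable type. All hypotheses and conclusions are étale local, so we work on $T'$ and shrink it as needed. Choose a flat model over a ring $\Lambda$ that is smooth over $\mathbb Z$. Then every geometric closed fibre $T'_k$ is F-liftable.

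(1) We may assume that all $T'_k$ are normal. A Frobenius lifting $\phi$ induces a Frobenius splitting of the smooth locus, by means of the determinant of $d\phi/p$ [BTLM]. The splitting extends to $T'_k$ by normality. So $T'$ is of dense F-pure type, and hence of dense F-injective type.

Schwede [Sc] proved that dense F-injective type implies Du Bois. Hara and Watanabe [HW] proved that a normal $\mathbb Q$-Gorenstein variety of dense F-pure type is log canonical. This gives (1).

(2) Spread $t'$ out to a section. After enlarging $\Lambda$, each of its reductions is an isolated complete intersection singular point with the same dimension and embedding dimension as $t'$. In the hypersurface case, the quadratic part of the equation also keeps its rank.

Kawakami and Takamatsu [KT] proved the following over any algebraically closed field of positive characteristic. An F-liftable normal isolated complete intersection of dimension at least three is either regular or a three-dimensional ordinary double point. (Ordinary double points of dimension at least four had been excluded, for odd $p$, in [Zd].) Applying this to one reduction with $p$ odd gives (2). ∎

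### Proof of Theorem C

For a smooth projective curve $\Gamma_W$ over $W$, let $\mathcal J$ be its first Greenberg transform. This is the $k$-scheme with
$$\mathcal J(D)=\Gamma_W(W_2(D))$$
for every $k$-algebra $D$. It is the reduction of Buium's first $p$-jet space, and it is a torsor over $\Gamma_k$ under the Frobenius pullback of the tangent bundle. We use the following result.

**Theorem (Buium [Bu, Proposition 1.10]).** *If $\Gamma_W$ has genus at least two and $p$ is odd, then $\mathcal J$ is affine.*

Let $T$ be the cone in Theorem C, with vertex $o$. Put $T^\circ=T\setminus\{o\}$. The projection $T^\circ\to\Gamma$ is a $\mathbb G_m$-torsor, so it is an affine morphism. Suppose that $(T,o)$ occurs up to retraction at a point $v$ of an affine scheme $V$ smooth over $M$.

**Step 1. Set-up.**

The morphism $\mathcal M\times_MV\to V$ is a good moduli space. By the étale local structure theorem [AHR, Theorem 4.12], we may replace $V$ by an affine étale neighbourhood of $v$ so that
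$$\mathcal M\times_MV=[Z/G],\qquad V=\operatorname{Spec}\mathcal O(Z)^G,$$
with $Z$ affine of finite type and $G$ reductive. Embed $G$ in $\mathrm{GL}_n$ and replace $Z$ by the affine scheme $(Z\times\mathrm{GL}_n)/G$. We may thus assume that $G=\mathrm{GL}_n$.

This presentation persists under affine étale base change on $V$. By Lemma 2.3, we may therefore also assume that there are morphisms
$$T'\xrightarrow{g}V\xrightarrow{f}T$$
with $T'$ affine, $fg$ étale, and $o$ in the image of $fg$. Let $Z^\circ$, $V^\circ$ and $T'^\circ$ be the preimages of $T^\circ$.

The scheme $Z$ is smooth over $\mathcal M$, so it is of F-liftable type by Theorem A. Choose a model $Z_\Lambda$ together with its $G$-action. We need two facts from invariant theory over $\Lambda$; see [Se] and [Al, Proposition 5.2.9 and §9].

- The ring $\mathcal O(Z_\Lambda)^G$ is finitely generated, and its spectrum $V_\Lambda$ is a model of $V$.
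- For every map $\Lambda\to k$, the morphism $V^\sharp:=\operatorname{Spec}\mathcal O(Z_k)^G\to V_k$ is integral and surjective.

Spread out all the remaining data, and fix one specialization with $p$ large.

**Step 2. The scheme $Z_k^\circ$ is affine.**

The Frobenius structure is a $W$-morphism to $Z_W$ from the thickening $W_2(Z_k)=\operatorname{Spec}W_2(\mathcal O(Z_k))$. Restrict it to the open set $Z^\circ_k$ and compose with $Z^\circ_W\to T^\circ_W\to\Gamma_W$. By the definition of $\mathcal J$, this gives a morphism
$$\psi:Z^\circ_k\to\mathcal J$$
over $\Gamma_k$.

The morphism $Z_k^\circ\to T^\circ_k\to\Gamma_k$ is affine, and $\mathcal J\to\Gamma_k$ is separated. Hence $\psi$ is affine. By Buium's theorem, $Z^\circ_k$ is an affine scheme.

**Step 3. The contradiction.**

The morphism $Z_k\to V^\sharp$ is a good quotient. So the preimage of $V_k^\circ$ in $V^\sharp$ is a good quotient of $Z^\circ_k$. By Step 2 and the uniqueness of categorical quotients, this preimage is the affine scheme $\operatorname{Spec}\mathcal O(Z_k^\circ)^G$.

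Affineness descends along integral surjections, by Chevalley's theorem. So $V_k^\circ$ is affine. Since $g$ is an affine morphism, $T_k'^\circ=g^{-1}(V_k^\circ)$ is affine as well.

But $T'_k$ is étale over $T_k$, and its image contains the vertex. So $T_k'^\circ$ is the complement of a nonempty finite set in an affine scheme of pure dimension two. Such a complement is never affine. ∎

## 6. Proof of Theorem D

Let $P$ and $Q$ be disjoint finite sets, and let $I\subset P\times Q$. We write $i$ for elements of $P$, $j$ for elements of $Q$, and $\nu$ for elements of either.

**Proposition 6.1.** *There are nonzero finite-dimensional vector spaces $U_\nu$ and a smooth projective toric variety $X$ whose Kuranishi space is the germ at $0$ of the scheme*
$$\mathcal K=\Bigl\{(\alpha_i:U_i^*\to\mathbb C^3)_{i\in P},\ (\beta_j:\mathbb C^3\to U_j)_{j\in Q}\ :\ \beta_j\alpha_i=0\text{ for all }(i,j)\in I\Bigr\}.$$

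*Proof.* Let $Y$ be a product of projective lines, with two factors for each $\nu$. Denote their hyperplane classes by $f_\nu$ and $w_\nu$. Put
$$L_i=\mathcal O(-2f_i+w_i),\qquad L_j=\mathcal O\Bigl(-2f_j+w_j+\sum_{i:\,(i,j)\notin I}f_i\Bigr).$$
By the Künneth formula, $L_\nu$ has cohomology only in degree one, and $U_\nu:=H^1(Y,L_\nu)$ is nonzero. Define
$$\mathcal E=\bigoplus_iL_i^{-1}\ \oplus\ \mathcal O^{3}\ \oplus\ \bigoplus_jL_j,\qquad X=\mathbb P(\mathcal E).$$
Then $X$ is a smooth projective toric variety. Let the torus $\mathbb T=(\mathbb C^*)^{P\sqcup Q}$ act on the displayed summands with weights $-e_i$, $0$ and $e_j$.

*Cohomology.* A line bundle on $Y$ with degree $-1$ on some factor has no cohomology. Apart from copies of $\mathcal O$ and of the $L_\nu$, the summands of $\mathcal End(\mathcal E)$ are of three kinds.

- A nontrivial summand involving some $L_\nu^{-1}$ has degree $-1$ on the factor $w_\nu$.
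- If $(i,j)\notin I$, then $L_i\otimes L_j$ has degree $-1$ on the factor $f_i$.
- If $(i,j)\in I$, then $L_i$ and $L_j$ are pulled back from disjoint sets of factors. The cup product $U_j\otimes U_i\to H^2(L_j\otimes L_i)$ is then an isomorphism, and there is no other cohomology.

Therefore
$$H^1(\mathcal End\,\mathcal E)=\bigoplus_i\operatorname{Hom}(U_i^*,\mathbb C^3)\oplus\bigoplus_j\operatorname{Hom}(\mathbb C^3,U_j),$$
with weights $e_i$ and $e_j$, and
$$H^2(\mathcal End\,\mathcal E)=\bigoplus_{(i,j)\in I}\operatorname{Hom}(U_i^*,U_j),$$
with weights $e_i+e_j$. The $(i,j)$-component of the Yoneda square of $(\alpha,\beta)$ is $\pm\beta_j\alpha_i$.

We have $H^q(\mathcal O_Y)=H^q(T_Y)=0$ for $q>0$. Every vector field on $Y$ lifts to $X$, because $\mathcal E$ is equivariant for a product of copies of $\mathrm{SL}_2$. The relative Euler and tangent sequences therefore give $\mathbb T$-equivariant isomorphisms
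$$H^q(Y,\mathcal End\,\mathcal E)\cong H^q(X,T_X),\qquad q=1,2.$$
They are induced by the action of endomorphisms on the fibres of $X\to Y$. So they carry commutators to Lie brackets, up to sign.

*The cup product is the whole obstruction.* The Kuranishi space is the zero scheme of a holomorphic germ $\kappa:H^1(T_X)\to H^2(T_X)$ with lowest term $\pm\frac12[\xi,\xi]$. Construct $\kappa$ from a Hermitian metric invariant under the maximal compact subgroup of $\mathbb T$. Then $\kappa$ is equivariant for that subgroup.

We now apply Wang's degree argument. There is only one way to write $e_i+e_j$ as a sum of the weights $e_\nu$. So the $(i,j)$-component of $\kappa$ is bilinear in $\alpha_i$ and $\beta_j$, with no higher terms. It therefore equals $\pm\beta_j\alpha_i$. ∎

*Proof of Theorem D.* Let
$$\mathcal I\subset(\mathbb P^2)^P\times(\mathbb P^{2\vee})^Q$$
be the scheme of configurations in which point $i$ lies on line $j$ for all $(i,j)\in I$.

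By Mnëv–Sturmfels universality [Va, §3; LV], we can choose $(P,Q,I)$ and $c\in\mathcal I(\mathbb C)$ such that $(\mathcal I,c)$ has the singularity type of $(S_{\mathbb C},s)$. Moreover, in $c$ the points are distinct, the lines are distinct, and each line is incident to at least two marked points.

Add two general points, and add the lines joining each of them to each old point. Near $c$, this only multiplies $\mathcal I$ by a smooth factor. So we may also assume that each point is incident to at least two distinct lines.

Let $\mathcal P_i\subset\mathcal O^3$ and $\mathcal L_j\subset\mathcal O^3$ be the tautological subbundles on $\mathcal I$, of ranks one and two. Consider the total space of the vector bundle
$$\bigoplus_i\mathcal Hom(U_i^*,\mathcal P_i)\oplus\bigoplus_j\mathcal Hom(\mathcal O^3/\mathcal L_j,U_j).$$
Let $\mathcal B$ be the open subset on which all components are nonzero. It is smooth over $\mathcal I$ and maps naturally to $\mathcal K$. Choose $b\in\mathcal B$ over $c$, with image $z\in\mathcal K$. We claim that $\mathcal B\to\mathcal K$ is a local isomorphism at $b$.

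Work over the local ring $\mathcal O_{\mathcal K,z}$. Given $i$, choose two distinct lines $j,j'$ incident to it. Suitable rows of $\beta_j$ and $\beta_{j'}$ form a $2\times3$ matrix with an invertible $2\times2$ minor. Its kernel is a rank-one subbundle containing the image of $\alpha_i$. Since $\alpha_i$ is nonzero at $z$, its image equals this subbundle.

Dually, the rows of each $\beta_j$ span a rank-one subbundle of $(\mathcal O^3)^*$. So $\ker\beta_j$ is a rank-two subbundle. The equations of $\mathcal K$ say exactly that these subbundles satisfy the incidences $I$. This constructs the inverse map and proves the claim.

Thus $(\mathcal K,z)$ has the singularity type of $(S_{\mathbb C},s)$. The scheme $\mathcal K$ is a cone, so scaling moves $z$ into any neighbourhood of the origin. Proposition 6.1 completes the proof. ∎

**What remains open.** We do not classify the singularities that occur on $\mathcal M$ or $M$. In particular, we do not decide whether every zero-dimensional singularity occurs, or whether the normal points of $\mathcal M$ are rational singularities.
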